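\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Zp}{\ZZ_{(p)}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Tt}{\widetilde{T}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Maps from tori and free actions on products of spheres]{Maps from Tori, Iterated Loop Spaces, and Almost Linear Rank Bounds for Free Actions on Products of Spheres}
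\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\setlength{\parskip}{.07in}

\section*{Introduction}

If an elementary abelian group $(\ZZ/p)^r$ acts freely on a product of $k$ spheres, then the \emph{rank conjecture} predicts that $r\le k$. This was recently proved for $p=2$, but it remains open at odd primes. Our aim here is to prove a bound that is independent of $p$, linear in $k$, and subpolynomial in the dimensions of the spheres. It shows that $r\le k^{1+o(1)}$, uniformly in $p$, whenever the dimensions are at most polynomial in $k$. This falls short of the conjectured inequality $r\le k$, which we do not prove. However, it determines the exponent of growth in that range, and it requires no hypothesis on the parity of the dimensions or on the action in cohomology.

We first fix notation. Let $G=(\ZZ/p)^r$ act freely and cellularly on a finite-dimensional CW complex
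\[
X\ \simeq\ S^{n_1}\times\cdots\times S^{n_k},\qquad n_i\ge 1,
\]
and put
\[
N=n_1+\cdots+n_k\ ,\qquad n=\min_i n_i\ ,\qquad R=\frac{N}{\max\{k,n\}}.
\]
Thus $R\ge1$, and $R$ is at most the average dimension of the spheres. Homology and cohomology have coefficients in $\FF_p$ unless others are indicated. We write $b(W)$ for the total Betti number of a space $W$, and $P(W;z)=\sum_i\dim H_i(W)\,z^i$ for its Poincar\'e series.

The main object of study is a space of maps from a torus. Suppose that $p$ is odd, and let $Y=X_{(p)}$ be the localization of $X$ at $p$. We use a functorial construction \cite{bk}, so that $G$ acts on $Y$ and the map $X\to Y$ is equivariant. Given $a\ge 1$, set
\[
T=\RR^a/\ZZ^a\ ,\qquad \Tt=\RR^a/p\ZZ^a\ ,\qquad E=\ZZ^a/p\ZZ^a.
\]
Then $E$ acts on $\Tt$ by translations, with quotient $T$. For each of the $p^{ar}$ homomorphisms $\varphi:E\to G$, a map $f:\Tt\to Y$ is called \emph{$\varphi$-equivariant} if
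\[
f(u+v)=\varphi(v)f(u)\qquad\text{for all } u\in\Tt,\ v\in E.
\]
Our technical result produces a component of $\Map(\Tt,Y)$ that contains equivariant maps for many $\varphi$, and yet has little homology.

\begin{theoremalpha}\label{thmA}
Assume that $p$ is odd, that $1\le a\le p$, and that $G$ acts trivially on $H^*(X;\QQ)$. Put
\[
c=\max\{1,\lceil (n-a)/2\rceil\}\qquad\text{and}\qquad z_0=\exp\big(-1/(c\,p^a)\big).
\]
Then there is a path component $\M$ of $\Map(\Tt,Y)$ with the following properties.
\begin{enumerate}
\item[(i).] The set $\Phi$ of those $\varphi\in\Hom(E,G)$ for which $\M$ contains a $\varphi$-equivariant map satisfies
\[
|\Phi|\ \ge\ p^{\,ar-ka2^{a-1}}.
\]
\item[(ii).] Let $\F$ be the fibre of the map $\M\to Y$ given by evaluation at the origin. Then $\pi_1(Y)$ acts trivially on $H_*(\F)$, and
\[
P(\F;z_0)\ \le\ p^{\,\frac32 k\,6^a}.
\]
\end{enumerate}
\end{theoremalpha}

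The case of one sphere shows what is at issue in (i). Let $a=1$, and let $\ZZ/p$ act on $S^{2m-1}\subseteq\CC^m$ by roots of unity. The loops $u\mapsto e^{2\pi iju/p}y$, for $0\le j<p$, are equivariant for the $p$ different choices of $\varphi$. When $m\ge2$ they are all homotopic, but when $m=1$ the winding number determines $\varphi$. So spheres of low dimension do force some loss. The point is that the loss is controlled by $k$ and $a$, and does not involve $r$.

The maps in (i) are fixed points of many different subgroups of $E\times G$. By an interpolation argument, this forces the equivariant cohomology of $\M$ to be large. Comparison with (ii) then bounds the rank.

\begin{theoremalpha}\label{thmB}
For every prime $p$ and every free action of $(\ZZ/p)^r$ on $X$,
\[
r\ \le\ 2600\cdot k\cdot 6^{\log_pR}.
\]
In particular, if $\varepsilon>0$ and $p\ge R^{\varepsilon}$, then $r\le 2600\cdot6^{1/\varepsilon}\,k$.
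\end{theoremalpha}

\noindent This is effective for large primes, while an inequality of VandeBogert and Walker, recalled below, is effective for small ones. Together they give an estimate in which $p$ does not appear.

\begin{theoremalpha}\label{thmC}
For every prime $p$ and every free action of $(\ZZ/p)^r$ on $X$,
\[
r\ \le\ 2600\cdot k\cdot\exp\sqrt{\log 6\cdot\log R}\,.
\]
In particular $r\le k^{1+o(1)}$ as $k\to\infty$, uniformly in $p$, provided that $\log R=o\big((\log k)^2\big)$.
\end{theoremalpha}

\noindent The exponent $1$ is optimal, since $(\ZZ/p)^k$ acts freely on any product of $k$ odd-dimensional spheres. We have not tried to optimize the constants.

Let us compare these statements with earlier work. The rank conjecture goes back to results of Smith \cite{smith}, Conner \cite{conner} and Heller \cite{heller} on one and two spheres. For spheres of equal dimension and odd $p$, it was proved by Carlsson \cite{carlsson} in the homologically trivial case and by Adem and Browder \cite{ab} in general. Okutan and Yal\c c\i n \cite{oy} treat homologically trivial actions when the dimensions are large compared with their differences. Hanke \cite{hanke} proved the conjecture for $p>3N$. VandeBogert \cite{vdb} proved it for $p=2$, and announced joint work with Walker that gives $r\le k(p-1)/\log_2p$ at every prime. As for bounds independent of $p$, a theorem of Browder \cite{browder} gives $r\le\min\{N,2^k-1\}$ for homologically trivial actions. For $X=S^3\times S^5\times\cdots\times S^{2k+1}$, these results leave open the possibility that $r$ has order $k^2$ for suitable $p$, whereas Theorem \ref{thmC} gives $k^{1+o(1)}$.

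The method has two antecedents. One is the theorem of Allday and Halperin \cite{ah} that the rational homotopy groups of a space bound the rank of a torus acting almost freely on it. The other is the comparison, in \cite{vdb}, between a count coming from Frobenius and the homology of a cyclic power. In topological terms the latter concerns the space $X^p$ of maps from $\ZZ/p$ to $X$ (see Lemma \ref{small}). Replacing $\ZZ/p$ by a torus is what removes the factor $p-1$.

Theorem \ref{thmA} is proved in \S1, and the interpolation argument occupies \S2. In \S3 we deduce Theorems \ref{thmB} and \ref{thmC}, and give some examples.

\section{Proof of Theorem \ref{thmA}}

The proof consists of three propositions. The first constructs $\M$, the second compares $\F$ with a product of iterated loop spaces of spheres, and the third estimates the homology of those loop spaces. Throughout this section the hypotheses of Theorem \ref{thmA} are in force.

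We write $\ll$ for coefficientwise inequality of power series. Let $F\to W\to B$ be a fibration over a connected base, where $F$ and $B$ have homology of finite type. If $\pi_1(B)$ acts on $H_*(F)$ through a finite $p$-group, then
\begin{equation}\label{serre}
P(W;z)\ \ll\ P(B;z)\,P(F;z).
\end{equation}
This follows from the Serre spectral sequence, since each local system $H_j(F)$ has a filtration with trivial quotients.

We also need the low-dimensional homotopy of $Y\simeq\prod S^{n_i}_{(p)}$. Denote by $b_i\in H^{n_i}(Y;\Zp)$ the class pulled back from the generator of the $i$-th factor. By Serre \cite{serre}, the homotopy groups of spheres have no $p$-torsion in degrees below $2p$. Hence for $j\le a$ the group $\pi_j=\pi_j(Y)$ is a free $\Zp$-module of rank at most $k$. A basis consists of the fundamental classes $\iota_i$ with $n_i=j$, together with the Whitehead squares $[\iota_i,\iota_i]$ with $n_i$ even and $2n_i-1=j$.

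Let $Y^j$ be the $j$-th stage of a functorial Postnikov tower of $Y$, so that $G$ acts on each $Y^j$. For $j\le a$, the $k$-invariant of $Y^j\to Y^{j-1}$ has component zero along each $\iota_i$. Its component along $[\iota_i,\iota_i]$ is a unit multiple of $b_i^2$, because the Whitehead square has Hopf invariant $\pm2$.

The space $Y$ is simple, so $G$ acts on $\pi_j$. This action is trivial for $j\le a$. Indeed, the kernel of the Hurewicz map is spanned by the Whitehead squares, which have odd degree. So $G$ fixes $\iota_i$ when $n_i$ is even, and therefore fixes $[\iota_i,\iota_i]$. The action on the torsion-free module $\pi_j$ is thus unipotent and of finite order, hence trivial.

For $\varphi\in\Hom(E,G)$, consider the bundles
\[
Y_\varphi=\Tt\times_EY\qquad\text{and}\qquad Y^j_\varphi=\Tt\times_EY^j
\]
over $T$, where $E$ acts on the fibres through $\varphi$. Their sections are the $\varphi$-equivariant maps from $\Tt$ to $Y$ and to $Y^j$. The next lemma takes care of the even-dimensional spheres.

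\begin{lemma}\label{even}
If $n_i$ is even, then there is a class $\widetilde b_i\in H^{n_i}(Y_\varphi;\Zp)$ whose pullback to $\Tt\times Y$ is $1\otimes b_i$.
\end{lemma}

\begin{proof}
The group $E$ acts trivially on $H^*(\Tt\times Y;\QQ)$. So pullback identifies $H^*(Y_\varphi;\QQ)$ with the algebra $H^*(T;\QQ)\otimes H^*(Y;\QQ)$, which we filter by degree in $T$. In particular the Serre spectral sequence of $Y_\varphi\to T$ degenerates rationally. Its $E_2$-term over $\Zp$ is torsion-free, so it degenerates over $\Zp$ as well. Hence $\Lambda=H^*(Y_\varphi;\Zp)$ is a subring of the algebra above, and for the induced filtration
\[
\gr\Lambda=H^*(T;\Zp)\otimes H^*(Y;\Zp).
\]
We must show that $1\otimes b_i\in\Lambda$.

Choose $\beta\in\Lambda$ of degree $n_i$ of the form $\beta=1\otimes b_i+\alpha$, where $\alpha$ has filtration at least $s\ge1$. Let
\[
\alpha_s\in H^s(T;\QQ)\otimes H^{n_i-s}(Y;\QQ)
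\]
be the component of $\alpha$ of degree $s$ in $T$. Since $b_i^2=0$, the element $\beta^2\in\Lambda$ has filtration at least $s$, and its component of degree $s$ is $2(1\otimes b_i)\alpha_s$. This component therefore lies in $\gr\Lambda$. Multiplication by $b_i$ sends the basic monomials of $H^*(Y;\Zp)$ of degree less than $n_i$ to distinct basic monomials, and $2$ is a unit. It follows that $\alpha_s\in\gr\Lambda$. So we can subtract from $\beta$ an element of $\Lambda$ to raise the filtration of $\alpha$. After at most $a$ such steps, $\alpha=0$.
\end{proof}

Call a map $f:\Tt\to Y^j$ \emph{admissible} if $f^*b_i=0$ whenever $n_i$ is even and $n_i\le j$. Likewise $f:\Tt\to Y$ is admissible if $f^*b_i=0$ whenever $n_i$ is even.

\begin{proposition}\label{component}
There is a path component $\M$ of $\Map(\Tt,Y)$, consisting of admissible maps, that satisfies Theorem \ref{thmA}\,\textnormal{(i)}.
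\end{proposition}

\begin{proof}
For $0\le j\le a$ we construct an admissible map $f_j:\Tt\to Y^j$ and a set $\Phi_j\subseteq\Hom(E,G)$ such that $f_j$ is homotopic to a $\varphi$-equivariant map for each $\varphi\in\Phi_j$. Since $Y^0$ is a point, we may take $\Phi_0=\Hom(E,G)$. We will arrange that
\begin{equation}\label{loss}
|\Phi_j|\ \ge\ p^{-kj\binom aj}\,|\Phi_{j-1}|.
\end{equation}
Note that in the standard bases the pullback $H^j(T;\Zp)\to H^j(\Tt;\Zp)$ is multiplication by $p^j$. So it is injective, and its image has index $p^{j\binom aj}$.

Suppose that $f_{j-1}$ and $\Phi_{j-1}$ are given. Let $\Sigma$ be the set of homotopy classes of maps $\Tt\to Y^j$ lying over the class of $f_{j-1}$. By admissibility the $k$-invariant pulls back to zero under $f_{j-1}$. Therefore $\Sigma$ is non-empty, and $H^j(\Tt;\pi_j)$ acts transitively on it.

Now fix $\varphi\in\Phi_{j-1}$, and let $\sigma$ be a section of $Y^{j-1}_\varphi$ whose associated map is homotopic to $f_{j-1}$. The fibration $Y^j_\varphi\to Y^{j-1}_\varphi$ is principal, because $\pi_1(Y)$ and $G$ act trivially on $\pi_j$. The obstruction to lifting $\sigma$ lies in $H^{j+1}(T;\pi_j)$. It pulls back to the obstruction to lifting $f_{j-1}$, so it vanishes. Let $\sigma'$ be a lift. We are free to modify $\sigma'$ by any element of $H^j(T;\pi_j)$. Consequently the classes in $\Sigma$ that contain $\varphi$-equivariant maps include a full orbit of the subgroup
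\[
H^j(T;\pi_j)\ \subseteq\ H^j(\Tt;\pi_j).
\]

If $j$ is odd, then every class in $\Sigma$ is admissible. The subgroup has at most $p^{kj\binom aj}$ orbits on $\Sigma$, so one orbit occurs for a set $\Phi_j$ of homomorphisms satisfying \eqref{loss}. Take $f_j$ in this orbit.

If $j$ is even, then $\pi_j$ is spanned by the $\iota_i$ with $n_i=j$. The map $f\mapsto(f^*b_i)_{n_i=j}$ is then an equivariant bijection from $\Sigma$ to $H^j(\Tt;\pi_j)$. So $\Sigma$ contains exactly one admissible class, and we take $f_j$ in it. For $n_i=j$, the classes $\widetilde b_i$ of Lemma \ref{even} come from $Y^j_\varphi$. We can modify $\sigma'$ so that all of them pull back to zero on $T$. The associated $\varphi$-equivariant map is then admissible, and hence homotopic to $f_j$. In this case we may take $\Phi_j=\Phi_{j-1}$.

Finally, the map $Y\to Y^a$ is $(a+1)$-connected. So every section of $Y^a_\varphi$ lifts to $Y_\varphi$ up to homotopy, and $[\Tt,Y]=[\Tt,Y^a]$. Let $\M$ be the component corresponding to $f_a$. Then $\Phi\supseteq\Phi_a$, and the assertion follows from \eqref{loss} and the identity $\sum_jj\binom aj=a2^{a-1}$.
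\end{proof}

We turn to the homology of this component. Write $\Omega^j_0S^m$ for the component of the constant map in $\Omega^jS^m$, with $\Omega^0_0S^m=S^m$, and put
\[
Q(j,m)=P(\Omega_0^jS^m;z).
\]

\begin{proposition}\label{fibre}
Let $\M$ be a component consisting of admissible maps, and let $\F$ be the fibre of $\M\to Y$. Then $\pi_1(Y)$ acts trivially on $H_*(\F)$, and
\[
P(\F;z)\ \ll\ \prod_{i=1}^k\ \prod_{j=1}^a Q(j,n_i)^{\binom aj}.
\]
\end{proposition}

\begin{proof}
Up to homotopy, $\M\to Y$ is the product of the corresponding fibrations for the $k$ factors of $Y$. For a circle the fibre is weakly contractible, and for every other factor the base is simply connected. This gives the first assertion. It remains to treat the component of an admissible map $f$ in the based mapping space $\Map_*(\Tt,S)$, where $S=S^m_{(p)}$ and $m\ge2$. Let $\eta\in H^m(S;\Zp)$ be the generator.

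Give $\Tt$ the product cell structure with $\binom aj$ cells of dimension $j$. Its cellular differential is zero. Attach the cells one at a time, in order of dimension, and consider one step $K\subseteq K'=K\cup e^j$. Let $\F_K$ and $\F_{K'}$ be the components of the restrictions of $f$ in $\Map_*(K,S)$ and $\Map_*(K',S)$. Restriction from $K'$ to $K$ is a principal $\Omega^jS$-fibration. We claim that its connecting map
\[
\partial:\pi_1(\F_K)\longrightarrow\pi_j(S)
\]
is zero. Granting this, $\F_{K'}\to\F_K$ has fibre $\Omega_0^jS$ and trivial monodromy in homology. The proposition then follows from \eqref{serre}.

A loop in $\F_K$, together with $f$, defines a map
\[
h:W'=(K\times S^1)\cup(K'\times\{*\})\longrightarrow S.
\]
The value of $\partial$ on the loop is the obstruction to extending $h$ over the one remaining cell $e^j\times e^1$ of $W=K'\times S^1$. The cellular differential of $W$ is zero. Since $j\le a$, only two cases need attention.

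If $j=m$, the obstruction vanishes because the attaching map of the cell is zero in homology. Suppose that $m$ is even and $j=2m-1$. Regard $h^*\eta$ as a class in $H^m(W;\Zp)=H^m(W';\Zp)$. By the description of the $k$-invariant, the image of the obstruction under the injection
\[
H^{2m}(W,W';\Zp)\hookrightarrow H^{2m}(W;\Zp)
\]
is a unit multiple of $(h^*\eta)^2$. But $f^*\eta=0$, so $h^*\eta$ is divisible by the generator of $H^1(S^1;\Zp)$. Its square is therefore zero.
\end{proof}

The mod $p$ homology of the loop spaces that appear can be bounded by a recursion. Put $\delta(j,m)=\max\{1,m-j\}$.

\begin{proposition}\label{loops}
Let $0\le j\le p$, $m\ge1$ and $L\in\ZZ$. Suppose that $0<z<1$ and $z^{\delta(j,m)}\le\exp(-p^{-L})$.
\begin{enumerate}
\item[(i).] If $m$ is odd, then $\log Q(j,m)\le2^{j+L}\log p$.
\item[(ii).] If $m$ is even and $j\ge1$, then $\log Q(j,m)\le\frac32\cdot2^{j+L}\log p$.
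\end{enumerate}
\end{proposition}

\begin{proof}
We prove (i) by induction on $j$, for all $m$ and $L$ at once. For $j\le1$,
\[
Q(j,m)\ \le\ \frac1{1-z^{\delta(j,m)}}\ \le\ \frac1{1-\exp(-p^{-L})}\ \le\ 1+p^L.
\]
Now $\log(1+p^L)$ is at most $(L+1)\log p$ if $L\ge0$, and at most $p^L$ if $L<0$. In both cases it is at most $2^L\log p$.

Let $j\ge2$. We may assume that $m\ge3$, since $Q(j,1)=1$. Put $m'=p(m-1)+1$, and let $J=J_{p-1}(S^{m-1})$ be the $(p-1)$-st stage of the James construction. There are $p$-local fibration sequences
\[
J\longrightarrow\Omega S^m\longrightarrow\Omega S^{m'}\qquad\text{and}\qquad S^{m-2}\longrightarrow\Omega J\longrightarrow\Omega S^{m'-2},
\]
due to James and Toda (see \cite{toda}, or \cite[Chapter 5]{neis}). Loop the first $j-1$ times and the second $j-2$ times. The resulting bases are simply connected because $j\le p$. So we may pass to identity components, and \eqref{serre} gives
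\begin{equation}\label{recursion}
Q(j,m)\ \ll\ Q(j-2,m-2)\,Q(j-1,m'-2)\,Q(j,m').
\end{equation}
Moreover
\[
\delta(j-2,m-2)=\delta(j,m)
\]
and
\[
\delta(j,m')\ \ge\ \delta(j-1,m'-2)\ =\ p(m-1)-j\ \ge\ p\,\delta(j,m).
\]
The last inequality holds for $m>j$ because $p(j-1)\ge j$. It holds for $m\le j$ because $p(m-1)-j\ge 2p-p$.

Put $m_\ell=p^\ell(m-1)+1$. The connectivity of $\Omega^jS^{m_\ell}$ tends to infinity with $\ell$, so iterating \eqref{recursion} yields
\[
Q(j,m)\ \ll\ \prod_{\ell\ge0}Q(j-2,m_\ell-2)\,Q(j-1,m_{\ell+1}-2).
\]
The inductive hypothesis applies to the two factors, with $L$ replaced by $L-\ell$ and $L-\ell-1$ respectively. Hence
\[
\log Q(j,m)\ \le\ \sum_{\ell\ge0}\big(2^{j-2+L-\ell}+2^{j-1+L-\ell-1}\big)\log p\ =\ 2^{j+L}\log p.
\]

For (ii), Serre's $p$-local splitting $\Omega S^m\simeq S^{m-1}\times\Omega S^{2m-1}$ \cite{serre} gives
\[
Q(j,m)=Q(j-1,m-1)\,Q(j,2m-1).
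\]
Statement (i) applies to both factors with the same value of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\M$ as in Proposition \ref{component}. For $j\le a$ we have $\delta(j,n_i)\ge\max\{1,n-a\}\ge c$. So Proposition \ref{loops} applies with $z=z_0$ and $L=a$. By Proposition \ref{fibre},
\[
\log P(\F;z_0)\ \le\ \frac32\,k\sum_{j=1}^a\binom aj2^{j+a}\log p\ \le\ \frac32\,k\,6^a\log p.\qedhere
\]
\end{proof}

\section{Equivariant cohomology and interpolation}

In this section we bound $|\Phi|$ from above. We keep the hypotheses and notation of Theorem \ref{thmA}.

The group $E\times G$ acts on $\Map(\Tt,Y)$ by
\[
\big((v,g)f\big)(u)=g\,f(u-v).
\]
Translations of $\Tt$ are homotopic to the identity, so $E$ preserves $\M$. Let $H\subseteq G$ be the stabilizer of $\M$, and let $h\le r$ be its rank. Then $E\times H$ acts on $\M$. If $f\in\M$ is $\varphi$-equivariant, then $\varphi(v)f$ is a translate of $f$ for each $v\in E$. Hence $\varphi(E)\subseteq H$ for every $\varphi\in\Phi$.

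We write $W_{h\Gamma}$ for the Borel construction of a $\Gamma$-space $W$, and $H^*_\Gamma(W)$ for its cohomology. Let
\[
B=\FF_p[t_1,\ldots,t_a]\subseteq H^*(BE)\qquad\text{and}\qquad\FF_p[x_1,\ldots,x_h]\subseteq H^*(BH)
\]
be the polynomial subalgebras generated by the Bocksteins of the classes of degree one.

\begin{proposition}\label{interp}
There are $|\Phi|\binom{c-1+h}{h}$ monomials in $x_1,\ldots,x_h$, each of polynomial degree at most $p^a(c+h)$, whose images in $H^*_{E\times H}(\M)$ are linearly independent over $B$.
\end{proposition}

\begin{proof}
Fix $\varphi\in\Phi$, and let $\M_\varphi\subseteq\M$ be the subspace of $\varphi$-equivariant maps. It is non-empty and invariant under $E\times H$. We first check that
\begin{equation}\label{inject}
\FF_p[x_1,\ldots,x_h]\longrightarrow H^*_H(\M_\varphi)\quad\text{is injective in polynomial degrees less than }c.
\end{equation}
For $c=1$ this just says that $\M_\varphi$ is non-empty. If $c\ge2$, then $n-a\ge3$. The fibre of $Y_\varphi\to T$ is $(n-1)$-connected, so the space of all sections is $(n-a-1)$-connected. Being connected, this space equals $\M_\varphi$. Hence $H^i(BH)\to H^i_H(\M_\varphi)$ is injective for $i\le n-a$, and \eqref{inject} follows because $2(c-1)\le n-a$.

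The graph of $\varphi$ acts trivially on $\M_\varphi$. So after composing the action with the automorphism $(v,g)\mapsto(v,\varphi(v)g)$ of $E\times H$, the factor $E$ acts trivially. Restriction to $\M_\varphi$ therefore gives a $B$-algebra homomorphism
\[
H^*_{E\times H}(\M)\longrightarrow H^*(BE)\otimes H^*_H(\M_\varphi),\qquad x_i\longmapsto\varphi^*x_i\otimes1+1\otimes x_i.
\]
Let $K$ be the fraction field of $B$, and let $\mathfrak m_\varphi\subseteq K[x_1,\ldots,x_h]$ be the ideal of the point $(\varphi^*x_1,\ldots,\varphi^*x_h)\in K^h$. By \eqref{inject}, any element of $B[x_1,\ldots,x_h]$ that vanishes in $H^*_{E\times H}(\M)$ belongs to $\mathfrak m_\varphi^c$.

Distinct homomorphisms $\varphi$ give distinct points. By the Chinese remainder theorem, the map
\[
\rho:K[x_1,\ldots,x_h]\longrightarrow\bigoplus_{\varphi\in\Phi}K[x_1,\ldots,x_h]/\mathfrak m_\varphi^c
\]
is onto. Its target has dimension $|\Phi|\binom{c-1+h}h$ over $K$.

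The coordinates of all these points lie in the set $A$ of $\FF_p$-linear forms in $t_1,\ldots,t_a$. Put $\omega(x)=\prod_{\lambda\in A}(x-\lambda)$. This polynomial is monic of degree $p^a$, so $K[x_1,\ldots,x_h]$ is spanned by the products
\[
\prod_{i=1}^hx_i^{\gamma_i}\,\omega(x_i)^{\beta_i},\qquad0\le\gamma_i<p^a,\quad\beta_i\ge0.
\]
Each $\omega(x_i)$ lies in every $\mathfrak m_\varphi$, so $\rho$ kills the products with $\sum\beta_i\ge c$. The others have degree at most $p^a(c+h)$. Hence we can choose monomials of at most this degree whose images under $\rho$ form a basis of the target. A $B$-linear relation among them in $H^*_{E\times H}(\M)$ would lie in $\ker\rho$, so every such relation is trivial.
\end{proof}

The freeness of the action enters through the following standard estimate.

\begin{lemma}\label{orbit}
For any prime $p$ and any subgroup $H\subseteq G$ of rank $h$,
\[
b(X/H)\ \le\ 2^k\binom{N+h}{h}.
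\]
\end{lemma}

\begin{proof}
Since $X$ is finite-dimensional, there is a largest $d$ with $H_d(X/H)\ne0$. Every finite $\FF_pH$-module has a filtration with trivial quotients. So homology above degree $d$ vanishes with coefficients in any such module, and $H_d(X/H;-)$ is left exact on them. The inclusion $\FF_p\subseteq\FF_pH$ therefore gives an injection $H_d(X/H)\hookrightarrow H_d(X)$, whence $d\le N$.

On the other hand $X/H\simeq X_{hH}$, so \eqref{serre} gives $P(X/H;z)\ll P(X;z)(1-z)^{-h}$. Now add the coefficients in degrees at most $N$.
\end{proof}

\begin{corollary}\label{upper}
In the situation of Theorem \ref{thmA},
\[
|\Phi|\ \le\ 2^{a+k}\,e^{2+2r}\,P(\F;z_0)\,\prod_{i=1}^r\frac{N+i}{c-1+i}.
\]
\end{corollary}

\begin{proof}
By Proposition \ref{interp}, for $0<z<1$,
\[
P(\M_{h(E\times H)};z)\ \ge\ |\Phi|\binom{c-1+h}h\,\frac{z^{2p^a(c+h)}}{(1-z^2)^a}.
\]
For an upper bound, consider the fibrations
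\[
\M_{hH}\longrightarrow\M_{h(E\times H)}\longrightarrow BE\qquad\text{and}\qquad\F\longrightarrow\M_{hH}\longrightarrow Y_{hH}.
\]
The monodromy of the second factors through $H$, by Theorem \ref{thmA}\,(ii). So \eqref{serre} applies to both. As $Y_{hH}$ has the mod $p$ homology of $X/H$, we get
\[
P(\M_{h(E\times H)};z)\ \le\ \frac{b(X/H)\,P(\F;z)}{(1-z)^a}.
\]
Take $z=z_0$, so that $z^{-2p^a(c+h)}\le e^{2+2h}$. By Lemma \ref{orbit},
\[
|\Phi|\ \le\ 2^{a+k}\,e^{2+2h}\,P(\F;z_0)\,\prod_{i=1}^h\frac{N+i}{c-1+i}.
\]
Since $c\le N$, the right side only increases when $h$ is replaced by $r$.
\end{proof}

\section{Inequalities for the rank}

We now combine the two estimates for $|\Phi|$. The first subsection contains the proofs of Theorems \ref{thmB} and \ref{thmC}, and the second gives some consequences.

\subsection*{Bounds from the torus}
The following inequality still contains the free parameter $a$.

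\begin{theorem}\label{param}
Assume that $3\le a\le p$, that $G$ acts trivially on $H^*(X;\QQ)$, and that $r\ge k$. Then
\[
\left(\frac{p^a}{15(a+2)R}\right)^{r}\ \le\ p^{\,2k\,6^a}.
\]
\end{theorem}

\begin{proof}
Let $\Theta$ be the product over $i$ in Corollary \ref{upper}. We have $c\ge n/(a+2)$. This is clear if $n\le a+2$, and otherwise $(n-a)/2\ge n/(a+2)$. Therefore
\[
\Theta\ \le\ \Big(\frac{N+1}c\Big)^r\ \le\ \Big(\frac{2(a+2)N}n\Big)^r.
\]
Since $r\ge k$ and $N\ge k$, we also have
\[
\Theta\ \le\ \binom{N+r}r\ \le\ \Big(e\,\Big(1+\frac Nr\Big)\Big)^r\ \le\ \Big(\frac{2eN}k\Big)^r.
\]
Together these give $\Theta\le(2(a+2)R)^r$.

Now $2e^2<15$ and $2^{a+k}e^2\le p^{k(a+3)}$. So Theorem \ref{thmA} and Corollary \ref{upper} yield
\[
\left(\frac{p^a}{15(a+2)R}\right)^{r}\ \le\ p^{\,k\left(a+3+a2^{a-1}+\frac32 6^a\right)}.
\]
It remains to note that $a+3+a2^{a-1}\le\frac126^a$ for $a\ge3$.
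\end{proof}

For small primes we use the inequality of VandeBogert and Walker announced in \cite{vdb}, whose case $p=2$ is proved there. We include a proof for completeness.

\begin{lemma}[VandeBogert--Walker]\label{small}
For every prime $p$ one has $p^r\le2^{k(p-1)}$. In particular $r<pk$.
\end{lemma}

\begin{proof}
We may replace $X$ by a finite-dimensional simplicial set with a free $G$-action. Let $G$ act diagonally on $X^p$, and let $\ZZ/p$ act on $X^p/G$ by cyclic permutation of the factors. The fixed simplices are the orbits of the tuples $(x,gx,\ldots,g^{p-1}x)$ with $g\in G$. So the fixed set is a disjoint union of $p^r$ copies of $X/G$.

The Smith inequality \cite[Chapter III]{bredon} states that, for an action of $\ZZ/p$ on a finite-dimensional complex, the total mod $p$ Betti number of the fixed set is at most that of the complex. Combining it with \eqref{serre} for the bundle $X^p/G\to X/G$, we obtain
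\[
p^r\,b(X/G)\ \le\ b(X^p/G)\ \le\ b(X)^{p-1}\,b(X/G).
\]
Here $b(X)=2^k$, and $0<b(X/G)<\infty$ by Lemma \ref{orbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $a=\lceil\log_pR\rceil+3$. Then $a\ge3$ and $6^a\le1296\cdot6^{\log_pR}$. If $p<17$ or $p<a$, then $p\le6^a$, and the theorem follows from Lemma \ref{small}. So assume that $p\ge17$ and $p\ge a$.

Let $G_0\subseteq G$ be the kernel of the action on the indecomposables of $H^*(X;\QQ)$, and let $r_0$ be its rank. The space of indecomposables has dimension $k$. Thus $G/G_0$ is a diagonalizable subgroup of $GL_k(\CC)$, and $r-r_0\le k$. The action of $G_0$ on $H^*(X;\QQ)$ is unipotent, and hence trivial.

We claim that $r_0\le2k\,6^a$. This is clear if $r_0<k$. Otherwise Theorem \ref{param} applies to $G_0$. Since $p^2\ge15(p+2)\ge15(a+2)$, we have
\[
\frac{p^a}{15(a+2)R}\ \ge\ \frac{p^3}{15(a+2)}\ \ge\ p,
\]
and the claim follows. Therefore
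\[
r\ \le\ k+2k\,6^a\ \le\ 2593\cdot k\cdot6^{\log_pR}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $\tau=\sqrt{\log6\cdot\log R}$. If $\log p\le\tau$, then Lemma \ref{small} gives $r<ke^\tau$. If $\log p>\tau$, then
\[
6^{\log_pR}=\exp(\tau^2/\log p)\le e^\tau,
\]
and we apply Theorem \ref{thmB}. Finally, if $\log R=o((\log k)^2)$, then $\tau=o(\log k)$.
\end{proof}

\subsection*{Consequences and examples}
Recall that the \emph{rank} of a finite group is the largest rank of an elementary abelian subgroup, taken over all primes. Since Theorem \ref{thmC} does not involve $p$, it applies to this invariant.

\begin{corollary}
A finite group acting freely and cellularly on $X$ has rank at most $2600\,k\exp\sqrt{\log6\cdot\log R}$. \qed
\end{corollary}

\begin{example}[Dimensions in arithmetic progression]
Let $X\simeq S^3\times S^5\times\cdots\times S^{2k+1}$ with $k\ge3$, so that $R=k+2$. The largest rank of a finite group acting freely on such a complex lies between
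\[
k\qquad\text{and}\qquad2600\,k\exp\sqrt{\log6\cdot\log(k+2)}.
\]
It is therefore $k^{1+o(1)}$. For fixed $\varepsilon>0$, Theorem \ref{thmB} gives a linear bound at all primes $p\ge(k+2)^\varepsilon$. Hanke's theorem gives the exact bound once $p>3k(k+2)$.
\end{example}

\begin{example}[Large dimensions]
One always has $R\le k\cdot(\max n_i)/(\min n_i)$. So the conclusion $r\le k^{1+o(1)}$ holds for spheres of arbitrarily large dimension, provided that the ratios of the dimensions are bounded by a fixed power of $k$.
\end{example}

\begin{remark}[Limits of the method]
The parameter $a$ must be large enough for $p^a$ to exceed $R$, while the torus $\Tt$ has $2^a$ cells, each of which contributes a loop space to $\F$. This is the source of the dependence on $R$. The argument does not give a linear bound that is independent of both $p$ and the dimensions, and it does not approach the constant $1$ in the rank conjecture.
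\end{remark}

\end{document}
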